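\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\pr}{pr}
\newcommand{\uHom}{\mathcal H\mathit{om}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
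\newtheorem{corollarys}[lemmas]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\title[Centres of orders of finite global dimension]{Centres of three-dimensional orders of finite global dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Van den Bergh suggested that every three-dimensional terminal Gorenstein
singularity is the centre of a homologically homogeneous order. We show that
$x^2+y^2z+z^5+t^5$ is not the centre of any prime order of finite global
dimension, whatever its Brauer class or ramification. We also give a rational
threefold singularity over which no faithful module-finite algebra has finite
global dimension. Both results follow from a structure theorem: if a
three-dimensional order has finite global dimension and period $e$, then the
torsion in the second homology of the resolved link of its centre is
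$(\ZZ/m)^2$ for a divisor $m$ of $e$. Sklyanin algebras attain this bound.
\end{abstract}
\maketitle

\section{Introduction}
Let $R$ be a complete local $\CC$-algebra with a three-dimensional terminal
Gorenstein singularity. In \cite{VdB1} Van den Bergh turned a crepant
resolution of $\Spec R$ into a homologically homogeneous $R$-algebra, and in an
appendix he asked what survives when no crepant resolution exists. A finite
extension of $R$ always has a crepant resolution, so some faithful
module-finite $R$-algebra is always homologically homogeneous. For
$x^2+y^2+z^2-t^{2b+1}$ he constructed a ramified example whose centre is
exactly $R$, and he suggested that this should be possible for all terminal
Gorenstein singularities \cite[Remark A.3]{VdB1}. The general problem of
deciding which rings are centres of homologically homogeneous algebras is
posed in \cite[\S3]{VdB2}.

Stafford and Van den Bergh proved that such centres have rational
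singularities \cite{SVdB}, and Ingalls and Yasuda proved that they are of klt
type \cite{IY}. In dimension two there are no further constraints. A klt
surface singularity is the centre of a skew group algebra, and a rational
surface singularity has a faithful module whose endomorphism ring has finite
global dimension \cite[\S3]{DITV}. Dao, Iyama, Takahashi and Vial \cite{DITV}
found obstructions in all dimensions for rings of the form $\End_R(M)$, in
terms of class groups and Grothendieck groups.

In this paper we find a new constraint in dimension three. It applies to every
module-finite algebra of finite global dimension. In particular the algebra may
be an order in a division algebra which ramifies along an arbitrary divisor.
The following example shows what to expect.

\begin{example}
Let $\Lambda$ be a three-dimensional Sklyanin algebra attached to a point of
order $n>1$ prime to $3$. It has global dimension three and PI degree $n$. Its
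centre is the hypersurface $\Phi(z_1,z_2,z_3)+g^n=0$, where $\Phi$ is a smooth
cubic \cite{ST}. The link $L$ of this singularity is a Seifert bundle over
$\PP^2$ with multiplicity $n$ along an elliptic curve, so
$H_2(L,\ZZ)\cong(\ZZ/n)^2$ by \cite[\S5]{Kollar}.
\end{example}

Our main result says that the torsion of the link always has this shape. Let
$R$ be the local ring of an irreducible three-dimensional complex analytic germ
$X$, with fraction field $K$. A \emph{model} of a finite extension $K'$ of $K$
is a projective resolution $Y$ of the normalization of $X$ in $K'$. The
\emph{link of $Y$} is the preimage in $Y$ of a small sphere around the origin
of $X$. It is a closed oriented $5$-manifold. If $K'=K$ and $X$ has an isolated
singularity, it can be taken to be the usual link of $X$.

\begin{maintheorem}\label{A}
Let $\Lambda$ be a module-finite $R$-algebra of finite global dimension. Let
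$D$ be a simple quotient of $K\otimes_R\Lambda$, let $K'$ be the centre of $D$,
and let $e$ be the order of $D$ in the Brauer group of $K'$. If $L$ is the link
of a model $Y$ of $K'$, then
\[
\Tors H_2(L,\ZZ)\cong(\ZZ/m)^2\qquad\text{for some $m$ dividing $e$.}
\]
Moreover $H^2(L,\QQ)$ is spanned by Chern classes of line bundles on $Y$.
\end{maintheorem}

The point is that the bound on the number of generators does not depend on
$D$. Hence one singularity can rule out all division algebras at once. This
disproves the suggestion in \cite{VdB1}, even with homological homogeneity
dropped.

\begin{maintheorem}\label{B}
The terminal Gorenstein singularity
\[
\CC[[x,y,z,t]]/(x^2+y^2z+z^5+t^5)
\]
is not the centre of any prime module-finite algebra of finite global
dimension. The same holds for $x^2+y^2z+z^{2g+1}+t^{2g+1}$ with $g\ge2$, for
$x^2+y^3+yz^3+t^9$ and for $x^2+y^3+z^5+t^{15}$.
\end{maintheorem}

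Homologically homogeneous algebras are products of prime rings
\cite[Theorem 5.3]{BH}, so they are covered. It also follows that
non-commutative resolutions cannot in general be made equivariant
(Corollary \ref{equivariant}).

Theorem \ref{A} allows the centre to grow and to have non-isolated
singularities. We use this to show that, for rational singularities, even the
passage to a finite extension may fail to help.

\begin{maintheorem}\label{C}
There is a three-dimensional complete local $\CC$-algebra with an isolated
rational singularity over which every faithful module-finite algebra has
infinite global dimension. One may take the completed cone over a Burniat
surface with $K^2=6$, for any sufficiently ample polarization.
\end{maintheorem}

By the results on surfaces quoted above, three is the smallest dimension in
which either phenomenon can occur.

Let us explain the proof of Theorem \ref{A}. Since $D$ may ramify, $\Lambda$
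does not define an Azumaya algebra on $L$, and the forgetful functor to
$R$-modules multiplies by the degree of $D$, which can destroy the torsion we
want to see. We therefore work with continuous families of finite-dimensional
$\Lambda$-modules. There are tautological families on a smooth variety
$\pi:P\to Y$ whose generic fibre is a Severi--Brauer variety. A torsion class
$a\in H_2(L)$ is represented by a surface which avoids the ramification. If one
invariant in $\ZZ/e$ vanishes, the family of modules on this surface extends
over a handlebody. We pair the extended family with the tautological one, using
a finite bimodule resolution of $\Lambda$, and integrate over the handlebody in
topological $K$-theory. The result is zero because $K^{-3}(\mathrm{point})=0$.
Thus the Poincar\'e dual of $a$ is killed by $\pi^*$, and duality on $L$
finishes the proof.

The use of torsion in $H^3$ goes back to Artin and Mumford \cite{AM}, and the
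bimodule resolution plays the role of the decomposition of the diagonal in
\cite{BS}. Topological $K$-theory of links was applied to modules over
hypersurfaces in \cite{BvS}. Proposition \ref{contract} is a local variant of
the Kempf--Ness retraction \cite{Neeman}. For the homology of links of compound
Du Val singularities see \cite{IK}.

We should say what is not proved. Theorem \ref{A} is only a necessary
condition, so it does not settle the problem in \cite[\S3]{VdB2} completely.
The singularity in Theorem \ref{C} is not klt, and we do not know a klt
example. The paper concerns the existence questions of \cite{VdB1}; it says
nothing about the Bondal--Orlov conjecture in higher dimension.

\section{Notations and conventions}\label{conventions}
Throughout, $X\subset\CC^\nu$ is a reduced irreducible analytic germ of
dimension three at the origin, $(R,\mathfrak m)$ is its local ring, and $K$ is
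the fraction field of $R$. A \emph{finite} $R$-algebra is an algebra over the
commutative ring $R$ which is finitely generated as an $R$-module. Modules are
left modules. Homology and cohomology have integer coefficients unless others
are indicated, and $\PD$ denotes Poincar\'e duality.

Put $X_{<s}=\{p\in X:|p|<s\}$ and $X_s=\{p\in X:|p|=s\}$. For a space $Z$ over
$X$ we write $Z_s$ for the preimage of $X_s$. Projective $R$-schemes and
coherent sheaves on them define analytic objects over $X_{<\epsilon}$ for small
$\epsilon$. We denote these by the same letters, and we shrink $\epsilon$
finitely often without comment. A regular integral scheme gives a connected
complex manifold.

Thus a model of $K'$ is a regular integral projective $R$-scheme $Y$ with
generic fibre $\Spec K'$. Models exist by Hironaka's theorem. The function
$|\cdot|$ on $Y$ has no critical values in $(0,\epsilon)$. Hence
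$Y\setminus Y_0\cong L\times(0,\epsilon)$, where $L=Y_s$ is the link, for any
$0<s<\epsilon$. The inclusion $Y_0\subset Y$ is a homotopy equivalence.

If $Z$ is a divisor in a complex manifold $W$, with irreducible components
$Z_i$, then duality gives an exact sequence
\begin{equation}\label{move}
H_2(W\setminus Z)\to H_2(W)\to\textstyle\bigoplus_i\ZZ,
\end{equation}
whose last map is given by the intersection numbers with the $Z_i$.

\section{Families of modules}
In this section and the next, $\Lambda$ is a finite $R$-algebra of finite
global dimension, and $\cA$ is a coherent sheaf of algebras on $X$ with stalk
$\Lambda$ at the origin.

\subsection{Pairing two families}
A \emph{family} on a compact space $Z$ consists of a continuous map
$\varphi:Z\to X$, a complex vector bundle $E$ on $Z$, and a structure of
$\cA\otimes\CC(\varphi(z))$-module on each fibre $E_z$, such that local
sections of $\cA$ act continuously. We denote the family by $E$. It \emph{lies
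over} a subset of $X$ if this subset contains $\varphi(Z)$. A \emph{homotopy}
is a family on $Z\times[0,1]$.

Put $\cA^e=\cA\boxtimes\cA^{\circ}$. We view $\cA$ as an $\cA^e$-module
supported on the diagonal of $X\times X$.

\begin{lemmas}\label{diagonal}
Near $(0,0)$ the module $\cA$ has a finite resolution $Q_\bullet$ by direct
summands of free $\cA^e$-modules of finite rank.
\end{lemmas}
\begin{proof}
The stalk $\Lambda^e$ of $\cA^e$ is noetherian and semiperfect. Its simple
right modules have the form $S\otimes_\CC S'$, with $S$ a simple right and $S'$
a simple left $\Lambda$-module. Let $F_\bullet$ be a free resolution of
$\Lambda$ over $\Lambda^e$. Both $\Lambda$ and $\Lambda^e$ are flat as right
$\Lambda$-modules, and $\Lambda^e\otimes_\Lambda S'=\Lambda\otimes_\CC S'$. So
$F_\bullet\otimes_\Lambda S'$ is a free resolution of $S'$. It follows that
\[
\Tor_i^{\Lambda^e}(S\otimes_\CC S',\Lambda)=\Tor_i^\Lambda(S,S'),
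\]
which vanishes for large $i$. Hence the minimal projective resolution of
$\Lambda$ over $\Lambda^e$ is finite. By coherence it extends to a
neighbourhood of $(0,0)$.
\end{proof}

Let $E$ and $F$ be families on $Z$ and $Z'$, with maps $\varphi$ and $\varphi'$
to $X$. We define a bounded complex $C(E,F)$ of vector bundles on $Z\times Z'$
by
\[
C(E,F)_{(z,z')}=\Hom_{\cA^e}\bigl(Q_\bullet,\Hom_\CC(E_z,F_{z'})\bigr).
\]
The stalks of $Q_\bullet$ are contractible away from the diagonal. Therefore
$C(E,F)$ is exact at $(z,z')$ whenever $\varphi(z)\ne\varphi'(z')$.

\subsection{Contracting a family}
Since $R$ is henselian, we may write $\Lambda=\Lambda_0\oplus J$, where
$J=\rad\Lambda$ and $\Lambda_0$ is a product of matrix algebras over $\CC$. Let
$S_i$ be the simple $\Lambda$-modules and let $e_i\in\Lambda_0$ be
corresponding primitive idempotents. For a family $E$ on $Z$ the $e_iE$ are
vector bundles. We put
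\[
E^{ss}=\textstyle\bigoplus_iS_i\otimes_\CC e_iE .
\]
This is a family on $Z$ lying over the origin.

\begin{propositions}\label{contract}
Given $n$ and $s>0$, there is $\delta>0$ such that every family $E$ of rank $n$
lying over $X_{<\delta}$ is homotopic to $E^{ss}$, by a homotopy lying over
$X_{<s}$.
\end{propositions}
\begin{proof}
Choose a finite-dimensional $\Lambda_0$-subbimodule $W\subset J$ which
generates $J$ over $R$, and a basis $a_1,\dots,a_k$ of $W$. Then
$\Lambda_0\oplus W$ generates $\cA$ over $\cO_X$. Let $U(\Lambda_0)$ be the
unitary group of $\Lambda_0$.

There are finitely many $\Lambda_0$-modules of dimension $n$, so we may fix
one, say $E_0$, and assume that all fibres of $E$ are of this type. Give $E_0$
a $U(\Lambda_0)$-invariant hermitian metric, and let $\Gamma$ be the compact
group of its unitary $\Lambda_0$-automorphisms. The pairs consisting of a point
$p\in X$ and an extension of the action on $E_0$ to $\cA\otimes\CC(p)$ form a
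$\Gamma$-invariant analytic germ
\[
\operatorname{Rep}\subset\CC^\nu\times\Hom_\CC(W,\End E_0).
\]
The origin is the module on which $J$ acts by zero.

Near the origin, $\operatorname{Rep}$ is the zero set of a $\Gamma$-invariant
nonnegative real analytic function, obtained by averaging. By \cite{Loj} its
gradient flow defines a continuous $\Gamma$-equivariant map $\rho$ from a small
ball to $\operatorname{Rep}$ which is the identity on $\operatorname{Rep}$. Let
$\Omega$ be the intersection of $\operatorname{Rep}$ with a sufficiently small
ball. Then $(v,\tau)\mapsto\rho(\tau v)$, for $0\le\tau\le1$, is an equivariant
contraction of $\Omega$ to the origin inside the part of $\operatorname{Rep}$
over $X_{<s}$.

It now suffices to find a $U(\Lambda_0)$-invariant metric on $E$ for which the
operator norms of the $a_i$ are bounded by a quantity which depends only on
$\delta$ and tends to zero with it. Indeed, $E$ is then given by a principal
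$\Gamma$-bundle with an equivariant map to $\Omega$, and we compose this map
with the contraction.

Choose $l\ge2$ with $J^l\subset\mathfrak mJ$. Each word of length $l$ in the
$a_i$ can be written as $\sum_ic_ia_i$ with $c_i\in\mathfrak m$. Given
$\theta>0$, take $\delta$ so small that $\sum_i|c_i|\le\theta^{l-1}$ on
$X_{<\delta}$ for each of these finitely many words. Let $\|\cdot\|$ be any
metric on $E$. By induction on the length $|w|$, a word $w$ acts on $E$ with
norm at most $c\,\theta^{|w|}$, where $c$ depends on $E$ but not on $w$. So
\[
\|v\|_1^2=\sum_w(2k\theta^2)^{-|w|}\|wv\|^2
\]
converges uniformly and defines a metric with
$\|a_iv\|_1^2\le2k\theta^2\|v\|_1^2$. Finally average this metric over
$U(\Lambda_0)$. Conjugation by $U(\Lambda_0)$ preserves $W$, so the $a_i$ now
have norm at most $c'\theta$, with $c'$ depending only on $\Lambda$ and the
$a_i$.
\end{proof}

\section{The homology of the link}
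Let $D$, $K'$, $e$, $Y$ and $L$ be as in Theorem \ref{A}.

\subsection{A Severi--Brauer model}
Let $P_\eta$ be the Severi--Brauer variety of $M_2(D)$ over $K'$. Its dimension
$d$ is positive. It carries a line bundle which geometrically is $\cO(e)$
\cite[\S5.4]{GS}. It also carries a vector bundle $\cF$ with an action of $D$
whose geometric fibres are simple modules.

Put $B=K'\otimes_R\Lambda$. Then $D$ is a quotient of $B$ as a $K'$-algebra.
Choose a semisimple subalgebra $B_0$ with $B=B_0\oplus\rad B$, and put
$\cE=B\otimes_{B_0}\cF$. This is a vector bundle which is locally projective
over $B\otimes_{K'}\cO_{P_\eta}$. Its geometric fibres are the projective
covers of those of $\cF$. Distinct $K$-embeddings of $K'$ in $\bar K$ give
non-isomorphic simple modules over $\bar K\otimes_R\Lambda$. Consequently the
sheaf $\uHom_\Lambda(\pr_1^*\cE,\pr_2^*\cF)$ on $P_\eta\times_KP_\eta$ is
invertible on the open and closed subscheme $P_\eta\times_{K'}P_\eta$, and it
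is zero elsewhere.

Extend $P_\eta$ to an integral projective $Y$-scheme, and extend $\cE$ and
$\cF$ to coherent sheaves with an action of $\Lambda$. After blowing up away
from the generic fibre and dividing by torsion, we obtain a projective morphism
\[
\pi:P\to Y
\]
with $P$ regular and with $\cE$ and $\cF$ locally free. Since $P$ is regular,
the line bundle above extends to a line bundle $\cH$ on $P$. Put $h=c_1(\cH)$.

The generic properties just described persist after inverting a suitable
nonzero $r\in\mathfrak m$. Let $X^\circ=\{r\ne0\}$, and let $Y^\circ$ and
$P^\circ$ be its preimages. We may assume the following.
\begin{enumerate}
\item $X^\circ$ is smooth, $\cA$ is locally free on it, and
$Y^\circ\to X^\circ$ is a finite unramified covering.
\item $P^\circ\to Y^\circ$ is a $\PP^d$-bundle, and $\cH$ has degree $e$ on its
fibres.
\item On $P^\circ$ the sheaf $\cE$ is locally projective over
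$\cA\otimes\cO_P$.
\item On $P^\circ\times_{X^\circ}P^\circ$ the sheaf
$\uHom_\cA(\pr_1^*\cE,\pr_2^*\cF)$ is invertible on
$P^\circ\times_{Y^\circ}P^\circ$ and zero elsewhere.
\end{enumerate}

\begin{lemmas}\label{generic}
On $P^\circ\times P^\circ$ the holomorphic complex $C(\cE,\cF)$ has a single
nonzero cohomology sheaf. This sheaf is invertible on the submanifold
$P^\circ\times_{Y^\circ}P^\circ$, which has codimension three.
\end{lemmas}
\begin{proof}
Put $\cM=\uHom(\pr_1^*\cE,\pr_2^*\cF)$. Let $\Delta$ be the diagonal of
$X^\circ$. Since $\cA^e$ is locally free over $X^\circ\times X^\circ$,
adjunction gives
\[
C(\cE,\cF)=R\uHom_{\cA\otimes_{\cO_X}\cA^\circ}
\bigl(\cA,R\uHom_{\cO_{X\times X}}(\cO_\Delta,\cM)\bigr).
\]
The map $P^\circ\times P^\circ\to X^\circ\times X^\circ$ is smooth. So, up to a
line bundle and a shift by three, the inner term is the restriction of $\cM$ to
$P^\circ\times_{X^\circ}P^\circ$. Up to the same twist and shift, $C(\cE,\cF)$
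is therefore $R\uHom_{\cA\otimes\cO}(\pr_1^*\cE,\pr_2^*\cF)$, computed on
$P^\circ\times_{X^\circ}P^\circ$. Now apply (3) and (4).
\end{proof}

\subsection{Lifting cycles}
Let $N\subset H_2(L)=H_2(Y\setminus Y_0)$ be the group of classes on which
every holomorphic line bundle on $Y$ has degree zero. It contains
$\Tors H_2(L)$. Let $G\subset H_2(P^\circ)$ be the preimage of $N$, and put
\[
G_0=\{b\in G:h\cdot b=0\}.
\]
Let $N_0\subset N$ be the image of $G_0$.

\begin{lemmas}\label{lift}
\begin{enumerate}
\item $N/N_0$ is cyclic, of order dividing $e$.
\item Every holomorphic line bundle on $P$ has degree zero on $G_0$.
\item If $b\in G_0$ has torsion image in $H_2(L)$, then it has torsion image in
$H_2(P\setminus P_0)$.
\end{enumerate}
\end{lemmas}
\begin{proof}
(1) Apply \eqref{move} to the divisor $r=0$ in $Y\setminus Y_0$. Its components
are restrictions of divisors on $Y$, so every class in $N$ comes from
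$H_2(Y^\circ)$. The fibres of $P^\circ\to Y^\circ$ are simply connected, so
$H_2(P^\circ)\to H_2(Y^\circ)$ is onto. Thus $G\to N$ is onto. A line in a
fibre maps to zero in $N$ and has $h$-degree $e$. Hence $N/N_0$ is a quotient
of the subgroup $h(G)/e\ZZ$ of $\ZZ/e$.

(2) Let $\cM$ be a line bundle on $P$, of degree $j$ on the fibres over
$Y^\circ$. Then $\cM'=\cM^{e}\otimes\cH^{-j}$ is trivial on these fibres. The
reflexive hull of $\pi_*\cM'$ is a line bundle on $Y$ whose pullback agrees
with $\cM'$ on $P^\circ$. So $\cM'$ has degree zero on $G$, and $\cM$ has
degree zero on $G_0$.

(3) We must show that $\xi\cdot b=0$ for all $\xi\in H^2(P\setminus P_0,\QQ)$.
After subtracting a multiple of $h$, we may assume that $\xi$ vanishes on the
fibres over $Y^\circ$. Then $\xi|_{P^\circ}=\pi^*u$ by the Leray--Hirsch
theorem. The projection formula shows that $e^du$ is the restriction of
$\pi_*(\xi h^d)\in H^2(Y\setminus Y_0,\QQ)$. This class vanishes on the torsion
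class $\pi_*b$.
\end{proof}

\subsection{Integration over a handlebody}
We identify $P\setminus P_0$, up to homotopy, with the closed oriented manifold
$P_s$. The map $\pi$ restricts to $\pi:P_s\to Y_s=L$.

\begin{propositions}\label{vanishing}
If $a\in N_0$, then $\pi^*\PD(a)=0$ in $H^3(P_s)$.
\end{propositions}
\begin{proof}
Fix $s_2<\epsilon$. By Proposition \ref{contract} we may choose first $s_1<s_2$
and then $s_0<s_1$, both positive, with the following properties.
\begin{itemize}
\item The family $E=\cE|_{P_{s_1}}$ is homotopic to $E^{ss}$ over $X_{<s_2}$.
\item Every family $F'$ over $X_{s_0}$ of the same rank as $\cF$ is homotopic
to $(F')^{ss}$ over $X_{<s_1}$.
\end{itemize}
We take $s=s_1$.

\emph{Step 1. A family on a handlebody.} By Thom's isotopy lemma,
$|\cdot|:X^\circ\to(0,\epsilon)$ is trivialized by the flow of a smooth vector
field. This field lifts to $P^\circ$, which is smooth and proper over
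$X^\circ$. Let $b\in G_0$ map to $a$. Represent $b$ by a smooth map
$\sigma_1:\Sigma\to P^\circ_{s_1}$ from a closed connected oriented surface.
Since $\dim L=5$, we may assume that $\pi\sigma_1$ is an embedding. Call its
image $\bar\Sigma\subset L$. The flow extends $\sigma_1$ to a map
\[
\sigma:\Sigma\times[s_0,s_2]\to P^\circ
\]
which sends $\Sigma\times\{s\}$ into $P_s$. Consider the family $\sigma^*\cF$.

The $e_i\cF$ are holomorphic vector bundles on $P$. By Lemma \ref{lift}(2)
their pullbacks to $\Sigma$ have degree zero, and so they are topologically
trivial. Hence the restriction of $\sigma^*\cF$ to $\Sigma\times\{s_0\}$ is
homotopic over $X_{<s_1}$ to a constant family. Let $M$ be a handlebody with
collar $\Sigma\times[s_0,s_2]$ and boundary $\Sigma\times\{s_2\}$. We extend
$\sigma^*\cF$ to a family $F$ on $M$, using the homotopy on a second collar and
the constant family on the remainder. Outside the first collar, $F$ lies over
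$X_{<s_1}$.

The complex $C(E,F)$ is exact on $P_{s_1}\times\partial M$. It therefore
defines a class in topological $K$-theory
\[
\kappa\in K^0(P_{s_1}\times M,P_{s_1}\times\partial M).
\]
As $M$ is parallelizable, the first projection has a Gysin map $\pr_!$ with
values in $K^{-3}(P_{s_1})=K^1(P_{s_1})$; see \cite[Ch.\ IV]{Karoubi}. We
compute $\pr_!\kappa$ in two ways.

\emph{Step 2. The class $\pr_!\kappa$ is zero.} The homotopy from $E$ to
$E^{ss}$ lies over $X_{<s_2}$, whereas $F|_{\partial M}$ lies over $X_{s_2}$.
So the complex remains exact on $P_{s_1}\times\partial M$ during the homotopy.
Hence $\kappa$ is the class of
\[
C(E^{ss},F)=\textstyle\bigoplus_i(e_iE)^\vee\boxtimes C(S_i,F).
\]
The class of $C(S_i,F)$ in $K^0(M,\partial M)$ pushes forward to
$K^{-3}(\mathrm{point})=0$. Thus $\pr_!\kappa=0$.

\emph{Step 3. The class $\pr_!\kappa$ determines $\pi^*\PD(a)$.} The only
points of $M$ over $X_{s_1}$ are those of $\Sigma\times\{s_1\}$. By Lemma
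\ref{generic}, the complex $C(E,F)$ is therefore exact outside
\[
Z=\{(p,(z,s_1)):\pi(p)=\pi\sigma_1(z)\}.
\]
Near $Z$, the map $(\pi,\pi\sigma)$ to $Y^\circ\times Y^\circ$ is transverse to
the diagonal. Indeed $\pi$ is a submersion onto $L$ there, and $\pi\sigma$ is
transverse to $L$. So $Z$ is a submanifold with a complex normal bundle of rank
three. It is a $\PP^d$-bundle over $\Sigma$, and hence is connected.

By Lemma \ref{generic} and the uniqueness of minimal free resolutions,
$C(\cE,\cF)$ is locally the sum of a contractible complex and a shifted Koszul
complex on three equations for $P^\circ\times_{Y^\circ}P^\circ$. So $C(E,F)$
restricts to a Bott generator on a normal disc to $Z$. By the Thom isomorphism,
$\kappa$ is the Gysin image of a class $\lambda\in K^0(Z)$ of rank $\pm1$.

The projection restricts to an embedding $j:Z\to P_{s_1}$ of real codimension
three, with image $\pi^{-1}(\bar\Sigma)$. Functoriality of Gysin maps gives
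$\pr_!\kappa=j_!\lambda$, for the induced $K$-orientation of $j$.

Recall that $K^1$ is represented by the infinite unitary group $U$. A generator
of $H^3(U)\cong\ZZ$ defines a natural map $x_3:K^1\to H^3$ which sends $0$ to
$0$ and is bijective on the $3$-sphere. Let $T$ be the Thom space of the normal
bundle of $j$. The class $j_!\lambda$ is pulled back, along the collapse map
$P_{s_1}\to T$, from a class on $T$ which restricts to a generator on a fibre
$3$-sphere. Since $Z$ is connected, $H^3(T)$ is generated by the Thom class and
is detected on that sphere. Hence
\[
x_3(\pr_!\kappa)=\pm\PD[\pi^{-1}(\bar\Sigma)]=\pm\pi^*\PD(a).
\]
Together with Step 2 this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
We have $\pi_*(h^d\pi^*c)=e^dc$ for $c\in H^3(L)$. So Proposition
\ref{vanishing} shows that $N_0$ is torsion. By Lemma \ref{lift}(1) we get
\begin{equation}\label{Ntors}
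N=\Tors H_2(L).
\end{equation}
This is equivalent to the last assertion of the theorem.

The universal coefficient theorem gives a natural isomorphism
\[
\Tors H^3(-)=\Hom(\Tors H_2(-),\QQ/\ZZ).
\]
Let $a\in N_0$. By Proposition \ref{vanishing}, the character $\PD(a)$ of $N$
vanishes on $\pi_*\Tors H_2(P_s)$. By Lemma \ref{lift}(3) this subgroup
contains $N_0$. Hence $\PD$ embeds $N_0$ in $\Hom(N/N_0,\QQ/\ZZ)$. So both
$N_0$ and $N/N_0$ are cyclic of order dividing $e$. It follows that $N$ is
generated by two elements and that its order divides $e^2$.

The linking form of a closed oriented $5$-manifold is nonsingular and
skew-symmetric. Hence $N$ has the form $A\oplus A$ or $A\oplus A\oplus\ZZ/2$
\cite{Wall}. The second case occurs exactly when the Stiefel--Whitney number
$w_2w_3$ is nonzero \cite{LMP}. Since $L$ is stably almost complex, $w_3=0$.
Thus $N\cong A\oplus A$, where $A$ is cyclic and $|A|^2$ divides $e^2$. \qed

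\section{Applications}
By Lemma \ref{approx} below, it suffices to prove Theorems \ref{B} and \ref{C}
for the corresponding convergent local rings.

\subsection{Terminal singularities}
\begin{lemmas}\label{link}
Let $f(y,z,t)$ be a weighted homogeneous polynomial of odd degree, with
positive integer weights and an isolated singularity. Let $g$ be the genus of
the weighted projective curve $f=0$, and let $L$ be the link of $x^2+f=0$. Then
$H_2(L)$ is finite and needs at least $2g$ generators.
\end{lemmas}
\begin{proof}
Let $V$ be a Seifert matrix of $f$ and let $L_f$ be the link of $f$. Up to
sign, $V$ is also a Seifert matrix of $x^2+f$ \cite{Sakamoto}. The intersection
forms of the two Milnor fibres give \cite{Milnor}
\[
H_1(L_f)=\coker(V+V^t),\qquad H_2(L)=\coker(V-V^t).
\]
The matrix $V$ is unimodular, and $-V^{-1}V^t$ represents the monodromy of $f$
or its inverse. This has odd order, so $-1$ is not an eigenvalue. Hence
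$\det(V-V^t)\ne0$, and $H_2(L)$ is finite. The two presentation matrices agree
modulo $2$. Since $L_f$ is a Seifert bundle over a curve of genus $g$, we get
\[
\dim H_2(L)\otimes\mathbb F_2=\dim H_1(L_f)\otimes\mathbb F_2\ge b_1(L_f)\ge2g.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The singularities in question are $x^2+f=0$, with $f$ as follows.
\[
\begin{array}{l|c|c|c|c}
f&\text{weights}&\text{degree}&\text{genus}&\text{section }t=0\\ \hline
y^2z+z^{2g+1}+t^{2g+1}&(g,1,1)&2g+1&g&D_{2g+2}\\
y^3+yz^3+t^9&(3,2,1)&9&3&E_7\\
y^3+z^5+t^{15}&(5,3,1)&15&4&E_8
\end{array}
\]
They are isolated compound Du Val singularities, so they are terminal
\cite{Reid}. By Lemma \ref{link}, $\Tors H_2(L)$ needs at least four
generators. A prime finite algebra with centre $R$ becomes central simple over
$K$. If it had finite global dimension, then Theorem \ref{A} with $K'=K$ would
show that two generators suffice.
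\end{proof}

The order in \cite[Remark A.3]{VdB1} is a skew group algebra formed from an
equivariant non-commutative crepant resolution of a double cover. The next
result shows where this construction breaks down.

\begin{corollarys}\label{equivariant}
The ring $R'=\CC[[x,y,z,u]]/(x^2+y^2z+z^5+u^{10})$ has a non-commutative
crepant resolution. The involution $u\mapsto-u$ does not extend to an
involutive automorphism of any prime finite algebra with centre $R'$ and finite
global dimension.
\end{corollarys}
\begin{proof}
The monodromy of the $D_6$ singularity has order $10$. So the family of
surfaces parametrized by $u$ has a simultaneous resolution \cite{Brieskorn},
and \cite[Corollary 3.2.11]{VdB1} gives the first statement. Suppose that the
involution extends to $\Lambda'$. Then $\Lambda'*\ZZ/2$ has finite global
dimension, and it is generically central simple over the ring of invariants.
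That ring is the first ring in Theorem \ref{B}. This contradicts Lemma
\ref{approx}, Lemma \ref{link} and Theorem \ref{A}.
\end{proof}

\subsection{Rational singularities}
\begin{lemmas}\label{fibre}
In the situation of Theorem \ref{A}, assume that $Y_0$ is a divisor with simple
normal crossings. Then $\Tors H_2(Y)$ is generated by two elements, and every
component of $Y_0$ has $p_g=0$.
\end{lemmas}
\begin{proof}
Let $a\in H_2(Y)$ have degree zero on all holomorphic line bundles. By
\eqref{move} it comes from $H_2(Y\setminus Y_0)$, and any preimage lies in $N$.
By \eqref{Ntors} we conclude that $a$ is torsion, and also that $\Tors H_2(L)$
maps onto $\Tors H_2(Y)$. This gives the first statement. It also shows that
$H^2(Y,\QQ)=H^2(Y_0,\QQ)$ is spanned by Chern classes of line bundles.

Let $S'$ be a component of $Y_0$, and let $S''$ be the union of the other
components. Suppose that $\tau\in H^2(S',\QQ)$ has degree zero on all curves.
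Then $\tau$ lifts to $H^2(S',S'\cap S'';\QQ)=H^2(Y_0,S'';\QQ)$, so it is the
restriction of a class on $Y_0$. Hence $\tau$ is a numerically trivial divisor
class, and $\tau=0$. Thus $H^2(S',\QQ)$ is spanned by divisors, and
$p_g(S')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $S$ be a Burniat surface with $K_S^2=6$. It is a minimal surface of general
type with $p_g=q=0$ and $H_1(S)\cong(\ZZ/2)^6$ \cite{Peters}. By duality
$\Tors H_2(S)\cong(\ZZ/2)^6$. Let $\cO_S(1)$ be ample, with
$H^i(S,\cO_S(k))=0$ for $i>0$ and $k\ge0$. Let $X$ be the germ at the vertex of
$\Spec\bigoplus_kH^0(S,\cO_S(k))$. It is resolved by the total space $\tilde X$
of $\cO_S(-1)$, and the vanishing shows that it has a rational singularity.

Suppose that $\Lambda$ is a faithful finite $R$-algebra of finite global
dimension. Then $K\otimes_R\Lambda\ne0$, so it has a simple quotient. Let $K'$
be the centre of this quotient. Choose a model $Y$ of $K'$ which dominates
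$\tilde X$ and for which $Y_0$ is a divisor with simple normal crossings. We
have maps $Y\to\tilde X\to S$, and some component $S'$ of $Y_0$ maps onto $S$.
Let $k$ be the degree of $S'\to S$.

The surface $S'$ is of general type, and $p_g(S')=0$ by Lemma \ref{fibre}. So
$\chi(\cO_{S'})\le1$. The ramification formula and the Bogomolov--Miyaoka--Yau
inequality for the minimal model of $S'$ give
\[
6k=kK_S^2\le\operatorname{vol}(K_{S'})\le9\chi(\cO_{S'})\le9 .
\]
Hence $k=1$, and $S'\to S$ is a sequence of blow-ups of points. The composition
\[
\Tors H_2(S')\to\Tors H_2(Y)\to\Tors H_2(S)
\]
is therefore an isomorphism. So $\Tors H_2(Y)$ maps onto $(\ZZ/2)^6$, which
contradicts Lemma \ref{fibre}.
\end{proof}

\appendix
\section{Complete local rings}
The completion $\hat R$ of $R$ is a domain. We denote its fraction field by
$\hat K$.

\begin{lemma}\label{approx}
Let $\hat\Lambda$ be a finite $\hat R$-algebra of finite global dimension. Then
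there is a finite $R$-algebra $\Lambda$ of finite global dimension and of the
same rank. If $\hat K\otimes\hat\Lambda$ is central simple over $\hat K$, we
may arrange that $K\otimes\Lambda$ is central simple over $K$.
\end{lemma}
\begin{proof}
Let $(T,\mathfrak n)$ be a convergent power series ring in three variables over
which $R$ is finite. Choose exact sequences of $\hat\Lambda$-modules
\begin{equation}\label{syzygy}
0\to\Omega_{i+1}\to\hat\Lambda^{b_i}\to\Omega_i\to0\qquad(0\le i<l),
\end{equation}
with $\Omega_0=\hat\Lambda/\rad\hat\Lambda$ and $\Omega_l$ projective. Choose
finite free $\hat T$-resolutions of $\hat\Lambda$ and of each $\Omega_i$. By
the horseshoe lemma, each sequence \eqref{syzygy} is induced by a termwise
split exact sequence of free resolutions, together with an isomorphism from the
cokernel of the middle resolution to $\hat\Lambda^{b_i}$.

The following data are given by finitely many matrices over $\hat T$: these
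complexes and isomorphisms, the multiplication of $\hat\Lambda$, the central
homomorphism $\hat R\to\hat\Lambda$, the actions on the $\Omega_i$, and maps
exhibiting $\Omega_l$ as a summand of a free module. An identity between maps
of finitely presented modules says that a matrix factors through a presentation
matrix. So, after introducing further unknown matrices, all axioms for these
data become polynomial equations with coefficients in $T$. We include the
$\hat\Lambda$-linearity of the maps in \eqref{syzygy} and the identity
$\mathfrak n\Omega_0=0$.

By Artin's theorem \cite{Artin}, the equations have a solution over $T$ which
agrees with the given one modulo an arbitrarily high power of $\mathfrak n$. A
sufficiently close approximation of a finite free resolution is again a
resolution \cite{Eisenbud}. We thus obtain a finite $R$-algebra $\Lambda$ and
exact sequences like \eqref{syzygy}, ending with a projective module. Nothing
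has changed modulo $\mathfrak n$, so the new $\Omega_0$ is
$\Lambda/\rad\Lambda$. Hence $\Lambda$ has finite global dimension. Its rank is
determined by the ranks in its free $T$-resolution, so it equals the rank $q$
of $\hat\Lambda$.

Assume finally that $\hat K\otimes\hat\Lambda$ is central simple. Then there
are elements $\lambda_1,\dots,\lambda_q\in\hat\Lambda$, a nonzero
$r\in\hat R$, and operators $u_{ij}$ of the form $v\mapsto\sum_ka_kvb_k$ with
$a_k,b_k\in\hat\Lambda$, such that
\[
r\hat\Lambda\subset\textstyle\sum_i\hat R\lambda_i,\qquad
u_{ij}(\lambda_k)=r\delta_{jk}\lambda_i .
\]
Add these conditions to the system of equations. For a close approximation we
still have $r\ne0$. The $\lambda_i$ then form a basis of $K\otimes\Lambda$, and
every $K$-linear endomorphism of $K\otimes\Lambda$ is a sum of two-sided
multiplications. Therefore $K\otimes\Lambda$ is central simple.
\end{proof}

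\end{document}
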